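\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\HH{\mathbb H^n}
\def\CC{\mathbb C}
\def\OO{\mathcal O}
\def\QQ{\mathcal Q}
\def\GG{\mathcal G}
\def\LL{\mathcal L}
\def\DD{\mathcal D}
\def\NN{\mathcal N}
\def\XX{\mathcal X}
\def\mm{\mathfrak m}
\def\qq{\mathfrak q}
\def\ee{\varepsilon}
\def\rr{\langle\rho\rangle}
\def\pp{1+\frac2n}
\def\Dirac{\boldsymbol\delta}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Compactness for the CR Yamabe problem]{Compactness for the CR Yamabe Problem in Dimensions Five to Twenty-One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact strictly pseudoconvex CR manifold of real dimension $2n+1$ with positive CR Yamabe constant, where $2\le n\le 10$. We prove that the set of all solutions of the CR Yamabe equation on $M$ is compact, unless $M$ is the standard sphere. No assumption is made on the energy, the umbilic points or the mass.
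\end{abstract}

\maketitle

\section{Introduction}

Once the Yamabe problem had been solved, Schoen asked whether the set of all its solutions is compact on every manifold other than the round sphere. Compactness in low dimensions was proved by Li and Zhu \cite{LZhu}, Druet \cite{Dr}, Marques \cite{Ma}, and Li and Zhang \cite{LZ}. Khuri, Marques and Schoen \cite{KMS} reached dimension $24$ with the help of the positive mass theorem. From dimension $25$ on there are counterexamples, due to Brendle \cite{Br2} and Brendle and Marques \cite{BM}.

The same question arises on a compact strictly pseudoconvex CR manifold $(M,\theta_0)$ of real dimension $2n+1$. When the CR Yamabe constant $Y(M,\theta_0)$ is positive, the contact forms $u^{\frac2n}\theta_0$ of constant Webster scalar curvature are given, up to scale, by the positive solutions of
\begin{equation}\label{Y}
L_{\theta_0}u:=-\Big(2+\frac2n\Big)\Delta_bu+R_{\theta_0}u=u^{\pp}.
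\end{equation}
Solutions exist by the work of Jerison and Lee \cite{JL1,JL2,JL3}, Gamara \cite{Ga}, and Gamara and Yacoub \cite{GY}. After normalization they are the stationary points of the CR Yamabe flow. Ho, Sheng and Wang \cite{HSW} proved that this flow converges when $n=1$ or $M$ is spherical, under hypotheses which ensure that the mass is positive.

Much less is known about the whole set of solutions. For $n=1$, Afeltra \cite{Af} proved compactness when the mass is positive at every point. By \cite{CMY,Ta}, this covers the embeddable manifolds other than the sphere. Afeltra and Pinamonti \cite{AP} showed that compactness can fail for $n=1$ in general. For $n=2$, Afeltra, Ho and Pinamonti \cite{AHP} proved compactness, again assuming that the mass is positive at every point. The positive mass theorems of \cite{CChY,CC} verify this assumption only for certain spherical manifolds.

Our main result is the following CR analogue of the theorem of Khuri, Marques and Schoen.

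\begin{theorem}\label{main}
Let $(M,\theta_0)$ be a compact connected strictly pseudoconvex CR manifold of real dimension $2n+1$ with $Y(M,\theta_0)>0$. Suppose that $2\le n\le10$ and that $M$ is not CR equivalent to $S^{2n+1}$. Then for every $k$ there is a constant $C$ such that all positive solutions of \eqref{Y} satisfy
$$C^{-1}\le u\le C,\qquad \|u\|_{C^k(M)}\le C.$$
\end{theorem}

\begin{cor}\label{cor}
Under the same assumptions, the stationary points of the CR Yamabe flow with unit volume form a compact set in the $C^\infty$ topology, and their Webster scalar curvatures take finitely many values.
\end{cor}

The restriction $n\le10$ enters only in Lemma \ref{positive}. We do not claim that it is optimal, and we treat only the critical exponent. Blow-up limits are identified by the recent Liouville theorem of Li \cite{Li}.

The plan of the proof is that of \cite{KMS}. A Pohozaev identity at a blow-up point compares the mass with a quadratic form in the Taylor coefficients of the CR structure. If this form is positive, the structure osculates the sphere to high order and the mass is nonpositive, contrary to a positive mass theorem. We select blow-up points and measure their range as in the work of Druet and Hebey; see \cite{Dr,He}.

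The main difficulty is the quadratic form. It is nonlocal, and its blocks are indexed by polynomials in the two variables $|z|^2$ and $t$. We write $M$ as a real hypersurface and diagonalize the reduced second variation in spherical harmonics. Its eigenvalues are determined by their zeros. (For the second variation in terms of the deformation tensor, see \cite{ACMY}.) In this basis dilations act by a difference operator, and summation by parts turns the Pohozaev form into a sum over the edges of a lattice. Each row and each column is then shown to contribute positively, by comparison with a single $4\times4$ matrix.

We also need positivity of the mass at points of high order osculation. As the results cited above do not provide it, we include a proof. It uses $(n,0)$-forms, and it extends the three-dimensional arguments of Chanillo, Chiu and Yang \cite{CCY}, Cheng, Malchiodi and Yang \cite{CMY}, and Takeuchi \cite{Ta}. In particular, the use of Stokes' theorem on a K\"ahler filling comes from \cite{Ta}.

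Section \ref{s2} fixes the notation. In section \ref{s3} we deduce Theorem \ref{main} from Propositions \ref{poho} and \ref{pmt}. Section \ref{s4} computes the second variation, section \ref{s5} treats the Pohozaev form, and section \ref{s6} proves Proposition \ref{poho}. Appendix \ref{A} proves Proposition \ref{pmt}, and Appendix \ref{B} contains an elementary inequality.

\section{Preliminaries and Notations}\label{s2}

Throughout, $n\ge2$ and $Y(M,\theta_0)>0$, so that $L_{\theta_0}$ has a positive Green's function. Our pseudohermitian conventions are those of \cite{Lee}, and $d$ is the Carnot--Carath\'eodory distance of $\theta_0$. We use freely the maximum principle, Harnack's inequality and the interior subelliptic estimates \cite{Bo,FS}. Their constants are uniform for structures close to the flat one. We pass to subsequences without comment.

By \cite{BdM}, \cite{HL} and \cite[Theorem 8.1]{Lem}, $M$ is the boundary of a smooth strictly pseudoconvex domain $\XX$ in a projective manifold of complex dimension $n+1$.

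\subsection{Graphs over the Heisenberg group}
We identify $\HH$ with the hypersurface $\re w=|z|^2$ in $\CC^n\times\CC$, with coordinates $z$ and $t=\im w$. Put
$$W=|z|^2+it,\qquad\rho=|W|^{\frac12},\qquad\rr=1+\rho,\qquad B_r=\{\rho<r\},$$
and let $\delta_\lambda(z,t)=(\lambda z,\lambda^2t)$. We fix a smooth cut-off function $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and write $\chi_r=\chi(\rho/r)$.

A small real function $F$ on a subset of $\HH$ defines a strictly pseudoconvex hypersurface $M_F=\{w=W+F(z,t)\}$. Let $\theta_F$ be the positive contact form on $M_F$ whose volume form, in the coordinates $(z,t)$, is the standard one. The operator $L_F=L_{\theta_F}$ is symmetric for the Haar measure. Its coefficients are smooth functions of the derivatives of $F$ of order at most four. The construction commutes with left translations. It also commutes with dilations, which act by
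$$F_\lambda=\lambda^{-2}F\circ\delta_\lambda,\qquad v_\lambda=\lambda^nv\circ\delta_\lambda,$$
with generators $DF=\rho\partial_\rho F-2F$ and $\DD v=\rho\partial_\rho v+nv$. In particular, the functional
\begin{equation}\label{I}
I_F(v)=\int\Big(\frac12vL_Fv-\frac n{2n+2}v^{2+\frac2n}\Big)
\end{equation}
is unchanged when $(F,v)$ is replaced by $(F_\lambda,v_\lambda)$.

We write $f=\OO(\omega)$ if $|X^If|\le C_I\,\omega\rr^{-|I|}$ for every word $X^I$ in the horizontal left-invariant vector fields. The symbol $\OO_0$ has the same meaning near the origin, with $\rho$ in place of $\rr$. Our weights will always be positive combinations of powers of $\rr$. Consider the Taylor expansion
$$L_F=L_0+L^{(1)}[F]+L^{(2)}[F,F]+\cdots,$$
with $L^{(2)}$ symmetric in its arguments. Suppose that $F=\OO(e\rr^2)$, where the weight $e$ is small, and that $v=\OO(\omega)$. Translating and dilating to a unit ball shows that the term of order $j$, and the remainder starting at order $j$, map $v$ to
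\begin{equation}\label{taylor}
\OO(e^j\omega\rr^{-2}).
\end{equation}
The same holds for the corresponding multilinear expressions.

\subsection{Bubbles}
The function $U=c_n|1+W|^{-n}$ solves $L_0U=U^{\pp}$ for a suitable $c_n>0$. Its translates and dilates are called bubbles. Each has exactly one critical point, a strict maximum. With $\Dirac$ the Dirac mass at the origin, we have
$$L_0\Gamma=\kappa\Dirac,\qquad\text{where }\Gamma=c_n\rho^{-2n},\quad\kappa=\int U^{\pp}.$$

\begin{theorem}[Li \cite{Li}]\label{liouville}
For $n\ge2$, every positive solution of $L_0v=v^{\pp}$ on $\HH$ is a bubble.
\end{theorem}

Let $\LL=L_0-(\pp)U^{\frac2n}$. Its finite energy kernel is spanned by the derivatives $Z_0,\dots,Z_{2n+1}$ of $U$ under dilations and translations \cite[Lemma 5]{MU}. Choose $\xi_i\in C_c^\infty(\HH)$ with $\int\xi_iZ_j=\delta_{ij}$.

\begin{lem}\label{linear}
Let $0<\sigma<2n$ and $|f|\le\rr^{-\sigma-2}$. There is a unique function $\GG f$ tending to zero at infinity with
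$$\LL\GG f=f-\sum_i\Big(\int fZ_i\Big)\xi_i,\qquad\int\xi_i\,\GG f=0\ \text{ for all }i.$$
It satisfies $|\GG f|\le C\rr^{-\sigma}$.
\end{lem}
\begin{proof}
Convolution with $\Gamma/\kappa$ inverts $L_0$ and takes the weight $\rr^{-\sigma-2}$ to $\rr^{-\sigma}$. Since $U^{\frac2n}\le C\rr^{-4}$, the operator $K=(\pp)L_0^{-1}U^{\frac2n}$ is compact on continuous functions with weight $\rr^{-\sigma}$. A solution of $\LL\phi=0$ tending to zero satisfies $\phi=K\phi$. By iteration it is $\OO(U)$, so it lies in the span of the $Z_i$. The Fredholm alternative now gives the result.
\end{proof}

By linearity the estimate extends to positive combinations of such weights. If $f=\OO(\rr^{-\sigma-2})$, then $\GG f=\OO(\rr^{-\sigma})$ by the interior estimates.

\subsection{Normal coordinates}
Every polynomial on $\HH$ is a sum of terms $\Phi(z)W^a\overline W{}^b$, where $\Phi$ is a harmonic polynomial on $\CC^n$ of bidegree $(j,k)$. Such a term has weight $j+k+2a+2b$. We call a polynomial \emph{normal} if all its terms satisfy $j+a\ge2$ and $k+b\ge2$. This is a variant of the normal form of Chern and Moser \cite{CM}. We fix norms $|\cdot|$ on the spaces of homogeneous polynomials.

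\begin{lem}\label{normal}
Every $x\in M$ is the center of holomorphic coordinates in which $\XX=\{\re w>|z|^2+F(z,\im w)\}$ and
$$F=F^{(4)}+\dots+F^{(n+2)}+\OO_0(\rho^{n+3}),$$
where $F^{(m)}$ is a real normal polynomial of weight $m$. The size of the chart and all bounds are uniform in $x$.
\end{lem}
\begin{proof}
Strict pseudoconvexity gives coordinates with $F=\OO_0(\rho^3)$. Let $m\ge3$, and let $f$ and $g$ be holomorphic polynomials of weights $m-1$ and $m$. The change $(z,w)\mapsto(z+f,w+g)$ preserves the terms of $F$ of lower weight and adds $\re(g-2\bar z\cdot f)$ to the term of weight $m$. Since $\overline W=2|z|^2-W$, every term with $k+b\le1$ has the form $g-2\bar z\cdot f$ on $\HH$. The terms with $j+a\le1$ are their conjugates. So we can remove these terms for $m=3,\dots,n+2$, using a fixed linear map at each step. There are no normal terms of weight $3$.
\end{proof}

In these coordinates we represent $u^{\frac2n}\theta_0$ as $\bar u^{\frac2n}\theta_F$. The quotient $\bar u/u$ is bounded above and below, with bounded derivatives, uniformly in $x$. Let $G_x$ be the Green's function of $M$ with pole at $x$, represented in the same way and normalized by $L_FG_x=\kappa\Dirac$. For a function $G$ on a punctured neighborhood of $0$ we set
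\begin{equation}\label{mass}
F^r=\chi_rF,\qquad G^r=\Gamma+\chi_r(G-\Gamma),\qquad\mm_r(G)=\int_{r\le\rho\le2r}G^rL_{F^r}G^r.
\end{equation}

\section{Proof of the main result assuming Propositions \ref{poho} and \ref{pmt}}\label{s3}

Let $u_\nu$ be positive solutions of \eqref{Y} and let $x_\nu\in M$. Take normal coordinates at $x_\nu$, with graph functions $F_\nu$. We may assume that these charts converge, so that $F_\nu\to F$ smoothly. Define $\ee_\nu$ and $v_\nu$ by
$$\ee_\nu^n\bar u_\nu(0)=U(0),\qquad v_\nu=\ee_\nu^n\,\bar u_\nu\circ\delta_{\ee_\nu}.$$
Then $v_\nu$ solves the CR Yamabe equation on the graph of $(F_\nu)_{\ee_\nu}$. Given $R_\nu\to\infty$ with $\ee_\nu R_\nu$ small, we say that the sequence is \emph{controlled up to $R_\nu$} if $v_\nu\to U$ in $C^\infty_{\rm loc}$ and
$$\tfrac12U\le v_\nu\le2U\quad\text{on }B_{8R_\nu}.$$
In that case $R_\nu^{2n}v_\nu\circ\delta_{R_\nu}$ converges smoothly on $B_8\setminus\{0\}$, and in $L^1$. By dominated convergence, the limiting operator maps the limit to $\kappa\Dirac$.

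\begin{prop}\label{poho}
Let $2\le n\le10$. There is $r_0>0$ such that the following holds for every sequence controlled up to $R_\nu$.

{\rm(i)} If $\ee_\nu R_\nu\to0$ and $R_\nu^{2n}v_\nu\circ\delta_{R_\nu}\to\Gamma+h$, then the $L_0$-harmonic function $h$ satisfies $h(0)\le0$.

{\rm(ii)} If $\ee_\nu R_\nu$ is a constant in $(0,r_0]$ and $G=\lim\ee_\nu^{-n}\bar u_\nu$, then
$$F=\OO_0(\rho^{n+3}),\qquad G=\Gamma+\OO_0(\rho^{1-n}),\qquad\limsup_{r\to0}\mm_r(G)\le0.$$
\end{prop}

\begin{prop}\label{pmt}
Let $n\ge2$. Suppose that $F=\OO_0(\rho^{n+3})$ and $G_x=\Gamma+\OO_0(\rho^{1-n})$ in normal coordinates at $x$. Then $\lim_{r\to0}\mm_r(G_x)$ exists. It is positive unless $M$ is CR equivalent to $S^{2n+1}$.
\end{prop}

For the rest of this section $n\le10$. Fix a small number $d_0>0$.

\begin{lem}\label{isolated}
Suppose that $x_\nu$ is a critical point of $u_\nu$, that $d_\nu\le d_0$, and that
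$$u_\nu\le Cd(\cdot,x_\nu)^{-n}\ \text{ on }\{d(\cdot,x_\nu)\le d_\nu/2\},\qquad d_\nu^n\sup_{d(\cdot,x_\nu)\le d_\nu/4}u_\nu\to\infty.$$
Then $\ee_\nu/d_\nu\to0$, and the sequence is controlled up to $cd_\nu/\ee_\nu$ for some $c>0$.
\end{lem}
\begin{proof}
The first hypothesis gives a uniform Harnack inequality on the annuli about $x_\nu$. After division by a Green's function with a distant pole, $u_\nu$ obeys the minimum principle. Hence $u_\nu\le Cu_\nu(x_\nu)$ on $\{d(\cdot,x_\nu)\le d_\nu/4\}$. It follows that $\ee_\nu/d_\nu\to0$ and that $v_\nu$ converges to an entire solution $v$ with $v(0)=U(0)$ and $dv(0)=0$. By Theorem \ref{liouville}, $v=U$.

Suppose that the last assertion fails. Let $R_\nu$ be the largest radius such that $\frac12U\le v_\nu\le2U$ on $B_{R_\nu}$. Then $R_\nu\to\infty$ and $\ee_\nu R_\nu/d_\nu\to0$ along a subsequence. By Harnack's inequality, $R_\nu^{2n}v_\nu\circ\delta_{R_\nu}$ converges on $\HH\setminus\{0\}$ to a positive function $\Gamma+h$, with $L_0h=0$ on $\HH$. Since $h\ge-\Gamma$, the maximum principle gives $h\ge0$. By the choice of $R_\nu$, $h$ is nonzero somewhere on $\partial B_1$. Therefore $h(0)>0$. This contradicts Proposition \ref{poho}(i), applied with $R_\nu/8$.
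\end{proof}

\begin{lem}\label{select}
There is a constant $C$ with the following property. Every solution $u$ has a finite set $S$ of critical points, containing a global maximum point, such that
$$d(x,y)^nu(x)\ge1\ \text{ for distinct }x,y\in S,\qquad u\le Cd(\cdot,S)^{-n}\ \text{ on }M.$$
\end{lem}
\begin{proof}
Start with a maximum point $x_1$. Let $x_{i+1}$ maximize $u$ among the critical points $y$ with $d(y,\{x_1,\dots,x_i\})^nu(y)\ge1$, as long as there are any. The values $u(x_i)$ do not increase, which gives the first property. The points are uniformly separated, so the process stops. At the end, $d(y,S)^nu(y)<1$ for every critical point $y$.

Suppose that $\max d(\cdot,S_\nu)^nu_\nu\to\infty$ along a sequence, and rescale at a point where the maximum is attained. The rescaled solutions are bounded on balls which exhaust $\HH$, so they converge to a bubble. Near its strict maximum we find critical points $y_\nu$ of $u_\nu$ with $d(y_\nu,S_\nu)^nu_\nu(y_\nu)\to\infty$, a contradiction.
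\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to bound $u$ from above. Indeed $\int u^{2+\frac2n}\ge Y(M,\theta_0)^{n+1}$, so Harnack's inequality and the interior estimates then give the remaining bounds. Suppose that $\max u_\nu\to\infty$. Let $S_\nu$ be given by Lemma \ref{select}, and let $d_\nu$ be the minimum of $d_0$ and the distances between distinct points of $S_\nu$.

\emph{Case 1: $d_\nu\to0$.} Choose $x_\nu,x_\nu'\in S_\nu$ at distance $d_\nu$, and put $w_\nu=d_\nu^n\bar u_\nu\circ\delta_{d_\nu}$ in normal coordinates at $x_\nu$. The rescaled sets $S_\nu$ converge to a discrete set $S\subset\HH$. It contains $0$ and the limit $y\ne0$ of the rescaled points $x'_\nu$. Off $S$, the functions $w_\nu$ are locally bounded and satisfy a uniform Harnack inequality. At the points corresponding to $x_\nu$ and $x'_\nu$ they are bounded below.

If $w_\nu$ were locally bounded on $\HH$, its limit would be a positive entire solution with two critical points, contrary to Theorem \ref{liouville}. So Lemma \ref{isolated} applies at some point of $S$. It shows that $w_\nu\to0$ on an annulus, and hence locally uniformly off $S$. By Harnack's inequality, $w_\nu$ must then be unbounded near $0$ and near $y$. Thus Lemma \ref{isolated} applies to both $x_\nu$ and $x_\nu'$, and Harnack's inequality shows that their scales $\ee_\nu$ and $\ee'_\nu$ are comparable.

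Consequently $(d_\nu/\ee_\nu)^nw_\nu$ converges off $S$ to a positive function $\Gamma+h$. Here $h$ is harmonic off $S\setminus\{0\}$ and unbounded near $y$. Since $h\ge-\Gamma$ and points are polar, the maximum principle gives $h\ge0$. Hence $h(0)>0$, contrary to Proposition \ref{poho}(i).

\emph{Case 2: $d_\nu\ge c>0$.} Let $x_\nu\in S_\nu$ be a global maximum point, with limit $x$. By Lemma \ref{isolated}, Proposition \ref{poho}(ii) applies. The limit $G$ satisfies $L_FG=\kappa\Dirac$, so $h=G-G_x$ is smooth near $0$. Represent $\ee_\nu^{-n}u_\nu$ by the Green's function of $M$, and keep only the contribution of a neighborhood of $x$. In the limit this gives $G\ge G_x$, so $h(0)\ge0$.

Now $G_x=G-h$ satisfies the hypothesis of Proposition \ref{pmt}. Since $G^r=G_x^r+\chi_rh$, we obtain
$$\mm_r(G)=\mm_r(G_x)+h(0)\int\Gamma L_0\chi_r+O(r)=\mm_r(G_x)+\kappa h(0)+O(r).$$
The right side has a positive limit. This contradicts Proposition \ref{poho}(ii).
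\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A solution $u$ of \eqref{Y} of volume $V=\int u^{2+\frac2n}$ gives a unit volume contact form of curvature $V^{\frac1{n+1}}$, and all stationary points arise in this way. Compactness follows from Theorem \ref{main}. The equation is real analytic and Fredholm in Folland--Stein H\"older spaces. Near a given solution, the Lyapunov--Schmidt reduction therefore identifies solutions with critical points of a real analytic function of finitely many variables. The critical values are $V/(2n+2)$. By the \L ojasiewicz inequality, $V$ is locally constant on the set of solutions. This set is compact, so $V$ takes finitely many values.
\end{proof}

\section{The second variation at the sphere}\label{s4}

For real $F,H\in C_c^\infty(\HH)$ define the symmetric bilinear form
\begin{equation}\label{Q}
\QQ(F,H)=\int\GG\big(L^{(1)}[F]U\big)\,L^{(1)}[H]U-\int UL^{(2)}[F,H]U.
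\end{equation}
Let $e_1,e_2$ be positive combinations of the weights $\rr^\mu$, $2\le\mu\le n+1$. If $F=\OO(e_1\rr^2)$ and $H=\OO(e_2\rr^2)$, then \eqref{taylor} and Lemma \ref{linear} give
\begin{equation}\label{Qbound}
|\QQ(F,H)|\le C\int_{\operatorname{supp}H}e_1e_2\,U^2\rr^{-2}.
\end{equation}
The Cayley transform $z'=2z/(w+1)$, $\zeta=(w-1)/(w+1)$ satisfies
$$1-|z'|^2-|\zeta|^2=|1-\zeta|^2(\re w-|z|^2),$$
and it takes $U$ to a constant solution $v_0$ on $S^{2n+1}$. Put $F^\sharp=|1-\zeta|^2F$, regarded as a function on the sphere. Let $F^\sharp_{pq}$ be its component in the space $\mathcal H_{pq}$ of spherical harmonics of bidegree $(p,q)$.

\begin{prop}\label{second}
We have $\int UL^{(1)}[F]U=0$, and there is $c_0>0$ such that
\begin{equation}\label{spec}
\QQ(F,F)=\sum_{p,q\ge2}\lambda_{pq}\|F^\sharp_{pq}\|_{L^2}^2,\qquad\lambda_{pq}=c_0\frac{\gamma(p)\gamma(q)}{\ell(p,q)},
\end{equation}
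where $\gamma(p)=p(p-1)(p+n)(p+n+1)$ and $\ell(p,q)=2pq+n(p+q)-n$.
\end{prop}
\begin{proof}
Consider a smooth family of hypersurfaces
$$N_s=\{Z\in\CC^{n+1}:1-|Z|^2=sf+O(s^2)\},$$
with contact forms which are standard at $s=0$. Let $I_s$ be the corresponding functionals \eqref{I}.

Since $v_0$ is critical for $I_0$, the derivative of $I_s(v_s)$ at $s=0$ is the same for all families $v_s$ through $v_0$. It therefore depends neither on the contact forms nor on the parametrization of $N_s$. So it is a $U(n+1)$-invariant linear functional of $f$, that is, a multiple of $\int f$. It vanishes for concentric spheres, hence for all $f$. This is the first assertion. By the automorphisms of the ball, the same holds at every bubble. Differentiating along the bubbles shows that $\partial_sI_s'(v_0)$ is orthogonal to the kernel of $I_0''(v_0)$.

We can therefore choose $v_s$ with $I_s'(v_s)=O(s^2)$. Two such families differ to first order by an element of that kernel. Thus the number $Q$ in
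$$I_s(v_s)=I_0(v_0)-\tfrac12s^2Q+O(s^3)$$
is independent of $v_s$, of the contact forms and of the parametrization. As the first variation vanishes, it is also independent of the second order term of $N_s$. Hence $Q$ is a $U(n+1)$-invariant quadratic form in $f$, and
$$Q=\sum_{p,q}\lambda_{pq}\|f_{pq}\|^2,\qquad\lambda_{pq}=\lambda_{qp}.$$
Taking the graphs $M_{sF}$ and $v_s=U-s\GG L^{(1)}[F]U$, we find $Q=\QQ(F,F)$ for $f=F^\sharp$. It remains to find $\lambda_{pq}$.

Use radial graphs, with the contact forms induced by their defining functions. The Webster curvature depends on four derivatives of $f$. It is affine in the fourth derivatives and at most quadratic in the third, and it contains no product of the two kinds. Hence its linearization $\mathcal A$ is an invariant differential operator of order at most $4$. Likewise the $s^2$ coefficient of $I_s(v_0)$ is $\int f\mathcal Bf$, with $\mathcal B$ symmetric, invariant and of order at most $6$. On $\mathcal H_{pq}$, the operator $I_0''(v_0)$ acts by a fixed positive multiple of
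$$2\Big(p+\frac n2\Big)\Big(q+\frac n2\Big)-\Big(\pp\Big)\frac{n^2}2=\ell(p,q).$$
So for $p+q\ge2$ we have, in terms of eigenvalues,
$$\ell(p,q)\lambda_{pq}=c\,|\mathcal A_{pq}|^2-2\ell(p,q)\mathcal B_{pq}=:\Pi(p,q).$$
Invariant differential operators on the sphere are polynomials in $\Delta_b$ and the Reeb field. Thus $\Pi$ is a polynomial in $(p+\frac n2)(q+\frac n2)$ and $p-q$, of total degree at most $8$ in $(p,q)$. In particular it is invariant under $(p,q)\mapsto(-n-q,-n-p)$.

If $q\le1$, every element of $\mathcal H_{pq}$ has the form $\overline Z\cdot V(Z)$ on the sphere, with $V$ a holomorphic polynomial vector field. The flow of $V$ produces hypersurfaces CR equivalent to the sphere. They carry exact solutions $v_s$ with $I_s(v_s)$ constant. Hence $\lambda_{pq}=0$ whenever $\min(p,q)\le1$. It follows that $\Pi$ is divisible by $p(p-1)q(q-1)$, and then by $\gamma(p)\gamma(q)$ because of its invariance. Comparing degrees gives $\Pi=c_0\gamma(p)\gamma(q)$.

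To find the sign of $c_0$, take a real $f\ne0$ in $\mathcal H_{22}$. We may choose $N_s$ to be circle bundles over $\mathbb{CP}^n$, with their connection forms. The Webster curvature is then the scalar curvature of a K\"ahler metric in a fixed class. The volume and the total curvature are constant, and so is $I_s(v_0)$. The linearized curvature is a nonzero multiple of the Lichnerowicz operator, whose kernel is $\mathcal H_{00}\oplus\mathcal H_{11}$. Since $\ell(2,2)>0$, we conclude that $Q>0$.
\end{proof}

\section{The Pohozaev quadratic form}\label{s5}

For a real normal polynomial $P=P^{(4)}+\dots+P^{(n+2)}$, put
$$\NN_R(P)=\sum_{m=4}^{n+1}|P^{(m)}|^2+|P^{(n+2)}|^2\log R.$$
The goal of this section is the following estimate.

\begin{prop}\label{form}
If $2\le n\le10$, there is $c>0$ such that, for all large $R$ and all such $P$,
$$\QQ\big(\chi_RP,D(\chi_RP)\big)\ge c\,\NN_R(P).$$
\end{prop}

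For any polynomial $P$ of weight at most $n+2$, the function $P^\sharp$ is integrable, so its components are defined. We first compute them. Write $(x)_a=x(x+1)\cdots(x+a-1)$. In this section $\Gamma(\cdot)$ is Euler's function.

Let $\Xi=(1+W)/2=(1-\zeta)^{-1}$. Fix a harmonic polynomial $\Phi$ of bidegree $(j,k)$, and consider polynomials
\begin{equation}\label{block}
P=\Phi(z)\sum_{a,b}c_{ab}\,\Xi^a\overline\Xi{}^b.
\end{equation}
Let $\Phi$ run through orthonormal bases of the spaces of harmonic polynomials. The resulting blocks are preserved by $D$. Their components in each $\mathcal H_{pq}$ are mutually orthogonal, and they vanish unless $p\ge j$ and $q\ge k$. So we may treat one block at a time. To \eqref{block} we attach the polynomial $f_P=\sum c_{ab}f_{ab}$ in $(p,q)$, where
$$f_{ab}=\frac{\Gamma(n+3-a-b)}{\Gamma(j+a-1)\Gamma(k+b-1)}\,(p-1)_a\,(p+n+2-b)_b\,(q-1)_b\,(q+n+2-a)_a.$$
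Note that $f_{ab}=0$ unless $j+a\ge2$ and $k+b\ge2$.

\begin{lem}\label{coeff}
Let $P,P'$ have the form \eqref{block}. For $p\ge\max(j,2)$ and $q\ge\max(k,2)$,
\begin{equation}\label{weights}
\lambda_{pq}\langle P^\sharp_{pq},P'^\sharp_{pq}\rangle=C\,\frac{p+q+n}{\ell(p,q)}A_{jk}(p)A_{kj}(q)\,f_P\overline{f_{P'}},
\end{equation}
where $C>0$ is independent of $p,q,P,P'$, and
$$A_{jk}(p)=\frac{(p+n+k-1)!\,p!\,(p-2)!}{(p-j)!\,(p+n+1)!\,(p+n-1)!}\asymp p^{j+k-n-3}.$$
If $P\ne0$ is normal and $\tau$ is the largest value of $a+b$ occurring in it, then $f_P$ has degree exactly $\tau$ in $p$ and at most $\tau$ in $q$.
\end{lem}
\begin{proof}
Put $N=n+j+k$, $p'=p-j$ and $q'=q-k$. Let $d\mu$ be the probability measure on the unit disc proportional to $(1-|\zeta|^2)^{N-1}$. Among the functions $\Phi(z')\phi(\zeta)$, those in $\mathcal H_{pq}$ are obtained when $\phi$ is a multiple of the disc polynomial
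$$\phi_{p'q'}=\frac{(-1)^{p'+q'}}{(N)_{p'+q'}}(1-|\zeta|^2)^{1-N}\partial_{\bar\zeta}^{p'}\partial_\zeta^{q'}(1-|\zeta|^2)^{N-1+p'+q'}.$$
Its norm is given by
$$\int|\phi_{p'q'}|^2d\mu=\frac{N\,p'!\,q'!}{(N+p'+q')(N)_{p'}(N)_{q'}};$$
see \cite{Ko}. Since $z=z'\Xi$, we have
$$(\Phi\,\Xi^a\overline\Xi{}^b)^\sharp=\Phi(z')(1-\zeta)^{-s}(1-\bar\zeta)^{-s'},\qquad s=j+a-1,\quad s'=k+b-1.$$
Integrate by parts, expand in power series and apply Gauss's summation formula. As $s+s'<N+1$, this gives
$$\int(1-\zeta)^{-s}(1-\bar\zeta)^{-s'}\overline{\phi_{p'q'}}\,d\mu=\frac{N!\,(s)_{p'}(s')_{q'}\,\Gamma(N+1-s-s')}{\Gamma(p'+N+1-s')\Gamma(q'+N+1-s)}.$$
The right side equals
$$N!\,f_{ab}\,\frac{(p-2)!\,(q-2)!}{(p+n+1)!\,(q+n+1)!}.$$
Together with \eqref{spec}, this proves \eqref{weights}.

If $a+b=\tau$ and $f_{ab}\neq0$, the coefficient of $p^\tau$ in $f_{ab}$ is a nonzero multiple of $(q-1)_b(q+n+2-a)_a$. These polynomials are linearly independent, because their values at $q=1,0,\dots,1-\tau$ form a triangular matrix with nonzero diagonal. The terms of $P$ with $a+b=\tau$ have the same exponents in the variables $W$ and $\Xi$. This proves the last statement.
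\end{proof}

\begin{lem}\label{difference}
With $f=f_P$, we have
\begin{align*}
(p+q+n)f_{DP}={}&(p-1)(p+n+k)f(p+1,q)-(p+n+1)(p-j)f(p-1,q)\\
&+(q-1)(q+n+j)f(p,q+1)-(q+n+1)(q-k)f(p,q-1).
\end{align*}
\end{lem}
\begin{proof}
Take $P=\Phi\,\Xi^a\overline\Xi{}^b$. Since $\rho\partial_\rho\Xi=2\Xi-1$,
\begin{equation}\label{Df}
f_{DP}=(j+k-2+2a+2b)f_{ab}-af_{a-1,b}-bf_{a,b-1}.
\end{equation}
We may assume $f_{ab}\ne0$, as otherwise all terms vanish. Put $x=p-2+a$, $y=q+n+2-a$ and $m=n+3-a-b$. Then $x+y=p+q+n$ and $f_{a-1,b}/f_{ab}=m(j+a-2)/(xy)$. The second and third terms in the statement, divided by $f_{ab}$, add up to
\begin{multline*}
\frac{(y+j+a-2)(y+a)(y-m)}y-\frac{(x-j-a+2)(x-a)(x+m)}x\\
=(p+q+n)\Big(q-p+n+2+j-m-a\frac{f_{a-1,b}}{f_{ab}}\Big).
\end{multline*}
The other two terms give the same expression with $(p,j,a)$ and $(q,k,b)$ exchanged. The sum agrees with \eqref{Df}.
\end{proof}

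For polynomials of weight at most $n+1$, we define $\QQ$ by the series \eqref{spec}. It converges by \eqref{weights}.

\begin{lem}\label{positive}
If $n\le10$ and $P\ne0$ is a real normal polynomial of weight at most $n+1$, then $\QQ(P,DP)>0$.
\end{lem}
\begin{proof}
We show that each nonzero block makes a positive contribution. Write $f=f_P$ and $A=A_{jk}$. Insert Lemma \ref{difference} in \eqref{weights}, take real parts, and sum over $p,q\le K$.

Consider the first two terms of Lemma \ref{difference} and sum by parts in $p$. There is no boundary term at $p=\max(j,2)$, since either $p=j$, or $j<2$ and $f(1,q)=0$. We have $j+k+2\tau\le n+1$, so $A(p)p^{2\tau}\le Cp^{-2}$, and similarly in $q$. Also $\ell(p,q)\ge pq$. Hence the boundary terms at $p=K$ add up to $O(1/K)$. In the limit we obtain the absolutely convergent series
\begin{equation}\label{edges}
\sum_qA_{kj}(q)\sum_pc(p,q)\re f(p,q)\overline{f(p+1,q)},
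\end{equation}
where
$$c(p,q)=\frac{A(p)(p-1)(p+n+k)}{\ell(p,q)}-\frac{A(p+1)(p+n+2)(p+1-j)}{\ell(p+1,q)}.$$
Write $\ell(p,q)=(2q+n)(p+\sigma)$, where $\sigma=n(q-1)/(2q+n)\in(0,n/2)$. The formula for $A$ gives
$$c(p,q)=\frac{1}{2q+n}\cdot\frac{(p+n+k)!\,p!\,(p-1)!}{(p-j)!\,(p+n+1)!\,(p+n)!}\Big(\frac{n-\sigma}{p+\sigma}+\frac\sigma{p+\sigma+1}\Big).$$

Fix $q$, and let $j_+=\max(2-j,0)$ and $k_+=\max(2-k,0)$. Every nonzero $f_{ab}$ is divisible by
$$\pi(p)=(p-1)_{j_+}(p+n+2-k_+)_{k_+}.$$
So $f(p,q)=\pi(p)g(p)$, where
$$\deg g\le\tau-j_+-k_+\le\frac{n-3}2<4.$$
The inner sum in \eqref{edges} is $\sum_pc_p\re g(p)\overline{g(p+1)}$, with $c_p=c(p,q)\pi(p)\pi(p+1)$. Explicitly,
$$c_p=\frac{(p-1)(p-1)!}{(p+n)!}\cdot\frac{(p+n+2)\,\alpha_j(p)\beta_k(p)}{2q+n}\Big(\frac{(n-\sigma)p}{p+\sigma}+\frac{\sigma p}{p+\sigma+1}\Big),$$
where
\begin{align*}
\alpha_0&=p(p+1),&\alpha_1&=p,&\alpha_j&=\frac{(p-2)!}{(p-j)!}\quad(j\ge2),\\
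\beta_0&=(p+n)(p+n+1),&\beta_1&=p+n+1,&\beta_k&=\frac{(p+n+k)!}{(p+n+2)!}\quad(k\ge2).
\end{align*}
All factors after the first are positive and nondecreasing in $p$. Since $n\le10$, it follows that $c_p$ is the product of $(p-1)(p-1)!/(p+10)!$ and a positive nondecreasing sequence. By Lemma \ref{discrete}, the inner sum in \eqref{edges} is positive unless $g=0$. As $f\ne0$ by Lemma \ref{coeff}, the sum \eqref{edges} is positive. The remaining two terms of Lemma \ref{difference} are treated in the same way, with $p$ and $q$ exchanged.
\end{proof}

\begin{proof}[Proof of Proposition \ref{form}]
Write $P=P'+P''$, where $P''=P^{(n+2)}$. By \eqref{Qbound}, the families $\chi_RP'$ and $D(\chi_RP')$ are Cauchy in the seminorm $\QQ^{1/2}$ as $R\to\infty$. Their spherical components converge to those of $P'$ and $DP'$. So Lemma \ref{positive} and finite dimensionality give
$$\QQ\big(\chi_RP',D(\chi_RP')\big)\ge c|P'|^2$$
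for large $R$. By \eqref{Qbound}, the mixed terms are at most $C|P'||P''|$ in absolute value. Next, $D(\chi_RP'')=n\chi_RP''+(\rho\partial_\rho\chi_R)P''$, so \eqref{Qbound} yields
$$\QQ\big(\chi_RP'',D(\chi_RP'')\big)\ge n\QQ(\chi_RP'',\chi_RP'')-C|P''|^2.$$

To bound the last form from below, keep only the terms of \eqref{spec} with $p\le R$ and $q\le2n+4$. For these, $\lambda_{pq}\le Cp^3$ and $\dim\mathcal H_{pq}\le Cp^n$. Moreover
$$\|((1-\chi_R)P'')^\sharp\|_{L^1}\le CR^{-n-4}|P''|.$$
Hence removing the cut-off changes the square root of this partial sum by at most $CR^{-(n+4)/2}|P''|$.

In each block of $P''$ we have $j+k+2\tau=n+2$. By Lemma \ref{coeff}, the coefficient of $p^\tau$ in $f$ is a polynomial in $q$ of degree at most $\tau$, which depends linearly and injectively on the block. It cannot vanish for all $q$ between $\max(k,2)$ and $2n+4$. Since $A_{jk}(p)p^{2\tau}\asymp1/p$, formula \eqref{weights} shows that the partial sum is at least $(c\log R-C)|P''|^2$. For large $R$ the logarithm absorbs the remaining terms.
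\end{proof}

\section{Proof of Proposition \ref{poho}}\label{s6}

We drop the index $\nu$ from $\ee$ and $R$, and assume $\ee R\le r_0$. Constants are independent of $\nu$ and of the size of $\ee R$. Put
$$a_\mu=\ee^\mu|F_\nu^{(\mu+2)}|\quad(2\le\mu\le n),\qquad a_{n+1}=\ee^{n+1},\qquad e=\sum_{\mu=2}^{n+1}a_\mu\rr^\mu,$$
and let $P=\sum_{\mu=2}^n\ee^\mu F_\nu^{(\mu+2)}$. We write $e(R)$ for the value of $e$ at $\rho=R$. On $B_{8R}$ we have $e\le C(\ee R)^2\le\eta$, where $\eta=Cr_0^2$.

By the inverse function theorem, there are translations and dilations tending to the identity which transform $v_\nu$ into a function $v$ with $\int(v-U)\xi_i=0$ for all $i$. They do not affect the limits in Proposition \ref{poho}. Let $\widehat F$ be the corresponding transform of $(F_\nu)_\ee$. On $B_{4R}$ we then have $L_{\widehat F}v=v^{\pp}$, $\frac13U\le v\le3U$, and
\begin{equation}\label{FP}
\widehat F=P+\OO\big((o(1)e+a_{n+1}\rr^{n+1})\rr^2\big).
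\end{equation}
Define
$$\widetilde F=\chi_R\widehat F,\qquad\phi=\chi_R(v-U),\qquad\tilde v=U+\phi,\qquad E=L_{\widetilde F}\tilde v-\tilde v^{\pp},$$
and
$$\beta=e(R)+\sup_{R/2\le\rho\le3R}|v/U-1|\le C.$$
The interior estimates give $v=\OO(U)$ on $B_{3R}$. Applied to the linear equation for $v-U$, they give $v-U=\OO(\beta U)$ for $R\le\rho\le2R$. Thus $E$ is supported in this annulus and $E=\OO(\beta R^{-2n-2})$.

\begin{lem}\label{pointwise}
Let $\omega'=\beta R^{1-2n}\rr^{-1}$, $\omega=eU+\omega'$ and $\psi=-\GG L^{(1)}[\widetilde F]U$. If $r_0$ is small and $\nu$ is large, then
$$\phi=\OO(\omega),\qquad|\phi-\psi|\le C(\eta+o(1))eU+C\omega'.$$
\end{lem}
\begin{proof}
The weight $\omega$ is comparable to a positive combination of the weights $\rr^{-\sigma}$ with $1\le\sigma\le2n-2$, so Lemma \ref{linear} applies to it. Let $\Lambda=\sup|\phi|/\omega$, which is finite. We have
$$(L_{\widetilde F}-V)\phi=-(L_{\widetilde F}-L_0)U+E,\qquad V=\OO(\rr^{-4}),$$
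so the interior estimates give $\phi=\OO((\Lambda+1)\omega)$. Next, $\LL\phi=-L^{(1)}[\widetilde F]U+f$, where
\begin{align*}
f={}&E-\big(L_{\widetilde F}-L_0-L^{(1)}[\widetilde F]\big)U-(L_{\widetilde F}-L_0)\phi\\
&+\Big(\tilde v^{\pp}-U^{\pp}-\Big(\pp\Big)U^{\frac2n}\phi\Big).
\end{align*}
The last term is at most $C\rr^{-4}|\phi|^2/U$. This is $o(1)\rr^{-2}|\phi|$, because $\phi/U$ is bounded and tends to zero locally uniformly. By \eqref{taylor},
$$|f|\le C\big(\omega'+(\eta+o(1))(\Lambda+1)\omega\big)\rr^{-2}.$$
Since $\phi=\GG\LL\phi=\psi+\GG f$ and $|\psi|\le CeU$, we get $\Lambda\le C+C(\eta+o(1))\Lambda$. Hence $\Lambda\le C$, and both estimates follow.
\end{proof}

\begin{lem}\label{balance}
If $r_0$ is small and $\nu$ is large, then
\begin{equation}\label{key}
R^{2n}\int\DD\tilde v\cdot E\ge cR^{2n}\NN_R(P)-C\beta e(R).
\end{equation}
\end{lem}
\begin{proof}
Let $H=D\widetilde F$, which is $\OO(e\rr^2)$ and supported in $\overline{B_{2R}}$. Differentiating the identity $I_{\widetilde F_\lambda}(\tilde v_\lambda)=I_{\widetilde F}(\tilde v)$ at $\lambda=1$ gives the Pohozaev identity
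$$\int\DD\tilde v\cdot E=-\frac12\int\tilde v\,L'\tilde v,\qquad L'=\frac d{ds}\Big|_{s=0}L_{\widetilde F+sH}.$$
Up to a remainder of order three, $L'=L^{(1)}[H]+2L^{(2)}[\widetilde F,H]$. The integral of $UL^{(1)}[H]U$ vanishes by Proposition \ref{second}. So the right side equals
$$-\int\phi L^{(1)}[H]U-\int UL^{(2)}[\widetilde F,H]U,$$
with an error of at most
$$C\int_{B_{2R}}\big(e\omega^2+e^2\omega U+e^3U^2\big)\rr^{-2}.$$
Replacing $\phi$ by $\psi$ turns the main term into $\QQ(\widetilde F,H)$. Use Lemma \ref{pointwise} and the bound $\omega'\le CU$ on $B_{2R}$. We find
$$\Big|\int\DD\tilde v\cdot E-\QQ(\widetilde F,D\widetilde F)\Big|\le C(\eta+o(1))\int_{B_{2R}}e^2U^2\rr^{-2}+C\int_{B_{2R}}eU\omega'\rr^{-2}.$$
Integration in polar coordinates gives
$$\int_{B_{2R}}e^2U^2\rr^{-2}\le C\NN_R(P)+Ca_{n+1}^2R^2,\qquad\int_{B_{2R}}eU\omega'\rr^{-2}\le C\beta e(R)R^{-2n}.$$
Note also that $a_{n+1}^2R^2\le e(R)^2R^{-2n}\le\beta e(R)R^{-2n}$.

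Finally, by \eqref{Qbound}, \eqref{FP} and Young's inequality, for each fixed $\eta'>0$,
$$\big|\QQ(\widetilde F,D\widetilde F)-\QQ(\chi_RP,D(\chi_RP))\big|\le(\eta'+o(1))\NN_R(P)+C_{\eta'}a_{n+1}^2R^2.$$
Choose $\eta'$ and $r_0$ small and apply Proposition \ref{form}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{poho}]
(i) Here $e(R)\to0$. Passing to the limit in \eqref{key}, we obtain
$$0\le\int\DD(\Gamma+\chi_1h)\,L_0(\chi_1h).$$
We have $\DD\Gamma=-n\Gamma$. By dilation invariance, $\int\DD f\,L_0f=0$ for every $f\in C_c^\infty$. So the integral equals $-n\kappa h(0)$, and $h(0)\le0$.

(ii) The left side of \eqref{key} is bounded. Hence $\NN_R(P)\le C\ee^{2n}$, with a constant which may depend on the fixed value of $\ee R$. That is,
$$\sum_{\mu<n}\ee^{2(\mu-n)}|F_\nu^{(\mu+2)}|^2+|F_\nu^{(n+2)}|^2\log R\le C.$$
Therefore $F^{(4)}=\dots=F^{(n+2)}=0$, and $F=\OO_0(\rho^{n+3})$. In the limit, the first estimate of Lemma \ref{pointwise} becomes
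$$G-\Gamma=\OO_0(\rho^{1-n}+\rho^{-1})=\OO_0(\rho^{1-n}).$$

Now apply \eqref{key} again with $R=r/\ee$, where $r$ is any small fixed number. This time $e(R)\to r^{n+1}$ and $\limsup\beta\le Cr^{n+1}$. In the notation of \eqref{mass}, we obtain
$$r^{2n}\int_{r\le\rho\le2r}\DD G^r\,L_{F^r}G^r\ge-Cr^{2n+2}.$$
On this annulus, $\DD G^r=-nG^r+O(r^{1-n})$ and $L_{F^r}G^r=O(r^{-n-1})$. Its volume is $O(r^{2n+2})$. Thus $\mm_r(G)\le Cr^2$.
\end{proof}

\appendix

\section{Positivity of the mass}\label{A}

Here we prove Proposition \ref{pmt}. Let $\theta$ be a contact form, with torsion $A$ and unitary admissible coframe $\theta^\alpha$. We integrate against $\theta\wedge d\theta^n/n!$. Put $\Theta=\theta^1\wedge\dots\wedge\theta^n$, and let $\Theta_\alpha$ be its contraction with the $\alpha$-th vector of the dual frame.

For a horizontal $(n,0)$-form $J=j\Theta$, let $\nabla'J=(j_\alpha)$ and $\nabla''J=(j_{\bar\alpha})$ denote the Tanaka--Webster derivatives. Define
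\begin{align*}
\qq(J)&=(n+1)|\nabla''J|^2-|\nabla'J|^2-R_\theta|J|^2,\\
\mathcal Pj&=-(n+1)j_{\bar\alpha\alpha}+j_{\alpha\bar\alpha}-R_\theta j.
\end{align*}
Then
\begin{equation}\label{div}
\qq(J)-\bar j\,\mathcal Pj=(n+1)(j_{\bar\alpha}\bar j)_{,\alpha}-(j_\alpha\bar j)_{,\bar\alpha}.
\end{equation}
The commutation formula $j_{\alpha\bar\alpha}-j_{\bar\alpha\alpha}=inj_0+R_\theta j$ of \cite{Lee} gives $\mathcal Pj=n(ij_0-j_{\bar\alpha\alpha})$.

The restriction to $M$ of an ambient $(n,0)$-form can be written as $\Upsilon=j\Theta+\theta\wedge\gamma^\alpha\Theta_\alpha$. We call $J=j\Theta$ its horizontal part. By the structure equations,
\begin{equation}\label{dU}
\begin{split}
d\Upsilon={}&(j_{\bar\alpha}-i\gamma^\alpha)\,\theta^{\bar\alpha}\wedge\Theta+(j_0-\gamma^\alpha{}_{,\alpha})\,\theta\wedge\Theta\\
&+(jA_{\bar\alpha\bar\beta}-\gamma^\alpha{}_{,\bar\beta})\,\theta\wedge\theta^{\bar\beta}\wedge\Theta_\alpha.
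\end{split}
\end{equation}
The choice $\gamma^\alpha=-ij_{\bar\alpha}$ gives Rumin's lift $\widetilde J$ \cite{Ru}. It is characterized by $d\widetilde J\equiv0$ modulo $\theta$, so it does not depend on $\theta$. From \eqref{dU} we read off three facts.
\begin{enumerate}
\item[(a)] If $d\Upsilon=0$, then $\Upsilon=\widetilde J$ and $\mathcal Pj=0$.
\item[(b)] If $d\widetilde J=0$ and $\nabla''J=0$, then $jA=0$.
\item[(c)] If $\Upsilon$ has compact support and $\gamma^\alpha=-ij_{\bar\alpha}+\gamma'^\alpha$, then
\begin{equation}\label{CS}
(-1)^ni^{n^2-1}\int\Upsilon\wedge d\overline\Upsilon=\frac1n\int\qq(J)-\int|\gamma'|^2.
\end{equation}
\end{enumerate}
For (c), wedge \eqref{dU} and integrate by parts. The left side becomes
$$\int\big(-ij\bar j_0+|\nabla''J|^2-|\gamma'|^2\big),$$
and the first two terms integrate to $\frac1n\int j\,\overline{\mathcal Pj}$. In particular, $\int\qq(J)$ does not depend on $\theta$.

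\begin{lem}\label{exact}
If $J=\partial_b\varphi$ for a smooth horizontal $(n-1,0)$-form $\varphi$ on $M$, then $\int_M\qq(J)\ge0$. If $J_\nu$ are such forms and $\int_M\qq(J_\nu)\to0$, then $d\widetilde J_\nu\to0$ in the sense of distributions.
\end{lem}
\begin{proof}
Fix a K\"ahler metric on the ambient manifold and a defining function $\varrho$ of $\XX$. Extend $\varphi$ to a smooth $(n-1,0)$-form $\varphi_1$ on $\overline\XX$. The horizontal part of $\partial\varphi_1$ is $J$. Apply Kohn's Hodge decomposition \cite[Chapter 3]{FK} to the $(n+1,1)$-form $*\partial\varphi_1$. It gives an $(n+1,2)$-form $\sigma$, smooth on $\overline\XX$ and in the domain of $\bar\partial^*$, such that $*\partial\varphi_1-\bar\partial^*\sigma$ is $\bar\partial$-closed.

Since $\bar\partial^*=-*\partial*$, the form $\Upsilon=\partial(\varphi_1+*\sigma)$ satisfies $\partial\Upsilon=0$ and $\partial^*\Upsilon=0$. The boundary condition on $\sigma$ says that $\partial\varrho\wedge*\sigma=0$ on $M$. So $*\sigma$ has no horizontal part, and the horizontal part of $\Upsilon$ is still $J$.

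By the K\"ahler identities, $d\Upsilon=\bar\partial\Upsilon$ is a primitive $(n,1)$-form. The Hodge--Riemann relations state that
$$(-1)^ni^{n^2-1}\,d\Upsilon\wedge d\overline\Upsilon$$
is then a positive multiple of $|d\Upsilon|^2$ times the volume form. (The sign can be checked on $d\bar z^0\wedge dz^1\wedge\dots\wedge dz^n$.) Stokes' theorem and \eqref{CS}, with $\theta=-i\partial\varrho$, yield
$$\frac1n\int_M\qq(J)=c\int_\XX|d\Upsilon|^2+\int_M|\gamma'|^2.$$
This proves the first statement. If the left side tends to zero, then $\Upsilon_\nu|_M-\widetilde J_\nu\to0$ in $L^2$. Moreover
$$\int_Md\Upsilon_\nu\wedge\xi=\pm\int_\XX d\Upsilon_\nu\wedge d\xi\to0$$
for every smooth $n$-form $\xi$ on $\overline\XX$. The second statement follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pmt}]
On $N=M\setminus\{x\}$ take the scalar flat contact form $\theta$ defined by $G_x$, so that $\theta=G_x^{2/n}\theta_F$ near $x$. The inversion $(\hat z,\hat w)=(z/w,1/w)$ takes the flat model $(\HH\setminus\{0\},\Gamma^{2/n}\theta_{F=0})$ to the punctured Heisenberg group, with a constant multiple of its standard form. By hypothesis, the region $\rho\asymp s$ of $N$ agrees with this model up to a relative error $O(s^{n+1})$, with all scale invariant derivatives. Its length scale is $s^{-1}$ and its volume is $O(s^{-2n-2})$.

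\emph{Step 1: forms with a pole at $x$.} Near $x$, the hypersurface $\{w=0\}$ meets $\overline\XX$ only at $x$. So it defines a closed divisor in a slightly larger strictly pseudoconvex domain. The Remmert reduction of that domain is a Stein space and is an isomorphism near $M$. Apply Cartan's Theorem B there to a high power of the ideal of $x$. We obtain functions $f_0,\dots,f_n$, holomorphic near $\overline\XX\setminus\{x\}$, such that $f_0-\hat w$ and $f_\alpha-\hat z_\alpha$ are holomorphic near $x$ and vanish at $x$ to as high an order as we wish.

Let $J_0$ be the horizontal part of $df_1\wedge\dots\wedge df_n$. Define $J_1$ by $df_0\wedge\dots\wedge df_n=c\,\theta\wedge J_1$ on $N$. In the flat model $J_0$ is parallel and nonzero, and we choose the constant $c$ so that $J_1=J_0$ there. Both ambient forms are closed. Hence $\mathcal PJ_0=0$ and $\nabla''J_1=0$. Comparison with the model gives
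\begin{equation}\label{decay}
|J_0-J_1|\le C\rho^{n+1},\qquad|\nabla'J_i|+|\nabla''J_i|\le C\rho^{n+2}\quad(i=0,1).
\end{equation}
In particular $\mm=-\int_N\qq(J_0)$ is finite.

\emph{Step 2: identification of the mass.} Consider the graph of $F^r$ with the contact form $(G_x^r)^{2/n}\theta_{F^r}$. It is the flat model for $\rho\ge2r$. After inversion it is therefore a smooth structure on $\mathbb R^{2n+1}$ with the same end as $N$. Let $J^r$ be the horizontal part of $d\hat z_1\wedge\dots\wedge d\hat z_n$ on it.

By (a) and \eqref{div}, the integrals of $\qq(J^r)$ and $\qq(J_0)$ are both given by the flux through the end. They are equal, because $J^r-J_0$ vanishes to high order at $x$. The derivatives of $J^r$ vanish for $\rho\ge2r$ and satisfy \eqref{decay}, so they contribute $O(r^2)$. The Webster curvature $R^r$ of this structure is supported in $r\le\rho\le2r$, where $R^r=O(r^{n+3})$ and $|J^r|^2$ equals a positive constant up to $O(r^{n+1})$. The total curvature is a fixed positive multiple of $\mm_r(G_x)$. Therefore
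$$\mm=\int R^r|J^r|^2+O(r^2)=c\,\mm_r(G_x)+O(r^2),\qquad c>0.$$
It remains to prove that $\mm>0$ unless $M$ is the sphere.

\emph{Step 3: nonnegativity.} Let $\mathcal S$ be the completion of the compactly supported $(n,0)$-forms on $N$ in the norm $\|\nabla'K\|_{L^2}+\|\nabla''K\|_{L^2}$. Since $Y(M,\theta_0)>0$ and $R_\theta=0$, Kato's inequality embeds $\mathcal S$ in $L^{2+\frac2n}$. By \eqref{decay} and a cut-off argument, $J_0-J_1\in\mathcal S$.

Let $\mathcal E\subset\mathcal S$ be the closure of the forms $\partial_b\varphi$ with $\varphi$ compactly supported. By Lemma \ref{exact} and the independence of $\theta$,
$$\int_N\qq(K)=(n+1)\|\nabla''K\|^2-\|\nabla'K\|^2\ge0\qquad\text{for }K\in\mathcal E.$$
So $\nabla''\mathcal E$ is closed in $L^2$. Choose $K\in\mathcal E$ which minimizes $\|\nabla''(J_0+K)\|$, and put $J=J_0+K$.

We claim that $\nabla''J=0$. Up to a constant, we may identify $\nabla''J$ with the $L^2$ form $\sigma=\partial_b^*J$ of type $(n-1,0)$. By minimality $\partial_b^*\partial_b\sigma=0$, and clearly $\partial_b^*\sigma=0$. The Kohn Laplacian is hypoelliptic in degree $n-1$ because $n\ge2$ \cite{FK}. Thus $\sigma$ is smooth. For any cut-off function $\eta$, integration by parts gives
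$$\|\eta\,\partial_b\sigma\|\le C\sup|\nabla_b\eta|\,\|\sigma\|.$$
Letting $\eta\to1$, we get $\partial_b\sigma=0$. So $\sigma$ is orthogonal to $\partial_b^*\mathcal S$. But $\sigma=\partial_b^*(J-J_1)$ and $J-J_1\in\mathcal S$. Hence $\sigma=0$, as claimed.

Since $\mathcal PJ_0=0$, the form $J_0$ is orthogonal to $\mathcal S$ for the Hermitian form $\int\qq$. Thus $-\|\nabla'J\|^2=\int\qq(J)=-\mm+\int\qq(K)$, that is,
$$\mm=\|\nabla'J\|^2+\int_N\qq(K)\ge0.$$

\emph{Step 4: rigidity.} Suppose that $\mm=0$. Then $J$ is horizontally parallel, so it is smooth and $|J|$ is constant. This constant is nonzero, because $J-J_0\in L^{2+\frac2n}$. Also $\int\qq(K)=0$, so $d\widetilde K=0$ by the second statement of Lemma \ref{exact}. Hence $d\widetilde J=0$, and $A=0$ by (b).

The Reeb field $T$ of $\theta$ therefore preserves the pseudohermitian structure. By comparison with the flat model, $T(\rho^{-2})$ is bounded near $x$, and $T(\im\hat w)$ tends to a nonzero constant at $x$. So the flow of $T$ is complete, and some orbit tends to $x$. The flow preserves the Carnot--Carath\'eodory distance of $\theta$, which is complete. It therefore carries every compact subset of $N$ into any given punctured neighborhood of $x$.

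The norm of the Chern tensor is invariant under the flow and tends to zero at $x$. So this tensor vanishes, and $M$ is spherical \cite{CM}. Every loop in $N$ is carried into a punctured ball, so $M$ is simply connected. Its developing map is a covering of $S^{2n+1}$, and hence a CR equivalence.
\end{proof}

\section{A discrete inequality}\label{B}

\begin{lem}\label{discrete}
Let $p_0\ge2$ be an integer. Suppose that $c_p$, $p\ge p_0$, is the product of $(p-1)(p-1)!/(p+10)!$ and a positive nondecreasing sequence. If $g\ne0$ is a complex polynomial of degree at most $3$, then
$$\sum_{p\ge p_0}c_p\re g(p)\overline{g(p+1)}>0,$$
provided that the series converges absolutely.
\end{lem}
\begin{proof}
We may assume that $g$ is real. For $a\ge0$ let $w_a=(a+1)(a+1)!/(a+12)!$. We first show that
$$B(g)=\frac{\sum_aw_a\,g(a)g(a+1)}{\sum_aw_a}$$
is positive definite in degree at most $3$. Put $\phi_i(a)=a(a-1)\cdots(a-i+1)$. By Gauss's summation formula, the mean of $\phi_i$ for the weight $w$ is $((i+1)!)^2(8-i)!/8!$. For $i=0,\dots,6$ these means are
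$$1,\quad\frac12,\quad\frac9{14},\quad\frac{12}7,\quad\frac{60}7,\quad\frac{540}7,\quad1260.$$
Now use the identities
$$\phi_i(a+1)=\phi_i(a)+i\phi_{i-1}(a),\qquad\phi_i\phi_j=\sum_ll!\binom il\binom jl\phi_{i+j-l}.$$
They show that the matrix of $28B$ in the basis $\phi_0,\dots,\phi_3$ is
$$\begin{pmatrix}28&28&32&75\\28&46&125&534\\32&125&636&4974\\75&534&4974&70992\end{pmatrix}.$$
Its leading principal minors are $28$, $504$, $59940$ and $349209225$. So $B$ is positive definite.

We pass from $w$ to $c$ by an argument of Kaluza \cite{Ka}. The ratios
$$r_a=\frac{w_{a+1}}{w_a}=\frac{(a+2)^2}{(a+1)(a+13)}$$
increase, since $(a+3)^2(a+1)(a+13)-(a+2)^3(a+14)=10a^2+28a+5$. Put $c'_a=c_{p_0+a}$. By hypothesis $c'_{a+1}/c'_a\ge r_{p_0-2+a}\ge r_a$. Define $\mu_i$ recursively by
$$c'_a=\sum_{i=0}^a\mu_iw_{a-i}.$$
Then $\mu_0>0$. If $\mu_0,\dots,\mu_a\ge0$, then
$$\mu_{a+1}w_0=c'_{a+1}-\sum_{i=0}^a\mu_ir_{a-i}w_{a-i}\ge c'_{a+1}-r_ac'_a\ge0.$$
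So all $\mu_i$ are nonnegative. By Fubini's theorem, the sum in the statement equals
$$\Big(\sum_aw_a\Big)\sum_{i\ge0}\mu_i\,B\big(g(\cdot+p_0+i)\big),$$
which is positive.
\end{proof}

\end{document}
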